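\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\es}{\eta^{\mathrm s}}
\newcommand{\er}{\eta^{\mathrm r}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Scattering with continuous asymptotic states]{The scattering problem for the Vlasov-HMF equation with continuous asymptotic states}
\author{Claude}
\date{Autonomous unpublished manuscript}

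\begin{document}

\begin{abstract}
We solve the scattering problem for the Vlasov-HMF equation for asymptotic states which are merely continuous and of any size. The only further assumption concerns the spatial average of the state. It holds for smooth Penrose stable averages, and it allows unstable ones. Every such state, if it is not homogeneous, is the uniform limit along the free flow of infinitely many global solutions. The proof is an iteration of convex integration type, in which plasma echoes cancel the slowly decaying field that a rough state would produce.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\mathbb Z$, with $dx$ normalized to have total mass one. The Vlasov-HMF equation for a density $f(t,x,v)$ on $\T\times\R$ is
\begin{equation}\label{HMF}
\partial_tf+v\,\partial_xf+\kappa\im\bigl(\zeta(t)e^{ix}\bigr)\partial_vf=0,
\qquad \zeta(t)=\iint e^{-ix}f(t,x,v)\,dx\,dv .
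\end{equation}
We call $\zeta$ the field. The interaction is repulsive for $\kappa>0$ and attractive for $\kappa<0$, and we allow both signs. A solution has the asymptotic state $\omega(x,v)$ if
\begin{equation}\label{scat}
\lim_{t\to+\infty}\|f(t,x+vt,v)-\omega(x,v)\|_\infty=0 .
\end{equation}
The forward problem of Landau damping is to find $\omega$ from $f(0)$. The backward, or scattering, problem is to find $f$ from $\omega$.

For the Vlasov-Poisson equation near a stable equilibrium, the forward problem was solved by Mouhot and Villani \cite{MV}, and the regularity was lowered to Gevrey 3 in \cite{BMM,IPWW}. For \eqref{HMF}, Faou and Rousset \cite{FR} showed that high Sobolev regularity is enough. Some regularity is needed, because of the small BGK waves of Lin and Zeng \cite{LZ}.

The scattering problem was first solved by Caglioti and Maffei \cite{CM}, for the one-dimensional Vlasov-Poisson equation and analytic states; see also \cite{HV}. Small Gevrey perturbations of stable equilibria, in any dimension, are treated in \cite{BCGIR,IPWW}. Our starting point is the work of Benedetto, Caglioti and Rossi \cite{BCR} on \eqref{HMF}. They take an analytic $\omega$ and assume the Penrose stability condition. They construct a solution on $[0,+\infty)$ if $\omega$ is close to a homogeneous state, and for large times otherwise \cite[Theorems 2.1 and 3.1]{BCR}. This solution is unique in an analytic class. In all these works the field decays because $\omega$ is regular.

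We prove that the inhomogeneous part of $\omega$ needs no regularity beyond continuity. Let $\omega$ be continuous, integrable and vanishing at infinity. Suppose that its average in $x$ is smooth and that the dispersion function of this average has no real zeros. Then there is a global solution satisfying \eqref{scat}, and $\int_0^\infty|\zeta|\,dt$ can be made as small as we like. If $\omega$ depends on $x$, there are infinitely many such solutions, even when $\omega$ is small and analytic. For existence and non-uniqueness, the two assumptions on the average can moreover be dropped on any compact set of velocities at which $\omega$ depends on $x$. The precise statement is Theorem \ref{main}. Continuity cannot be weakened in the class of continuous solutions, since the limit in \eqref{scat} is uniform.

The field of a freely moving continuous state need not even be integrable in time, so we cannot perturb around the free flow. We use the following mechanism instead. A pulse of the field of size $1/S$, at a large time $S$, hardly changes the velocities, but it changes the coordinate $x-vt$ by a quantity of order one. Seen from times much smaller than $S$, it replaces the asymptotic state $g$ by an average $Pg$ over nearby positions. With pairs of pulses we can prescribe small variations of the first Fourier mode of $Pg$, which is the source of the field. Thus late pulses can cancel the field at earlier times. The pulses have to be generated by the solution itself. The source they require tends to zero as $S\to\infty$, and it is supplied in the same way by much later pulses.

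Several ingredients have a history. The description by characteristics with data at infinity is that of \cite{CM}. The effect of two pulses is the plasma echo \cite{GOM}, whose expression through Bessel functions is classical \cite{OG,S}. Long chains of echoes were constructed by Bedrossian \cite{B}, and Luo \cite{Luo} has superposed infinitely many well-separated chains to obtain growth of Sobolev norms. Cancelling an error by the average effect of much faster oscillations is the idea of convex integration \cite{N,DS}. Linearizing at a nonzero pulse to gain surjectivity is an instance of Coron's return method \cite{Co}.

In Section 2 we estimate the flow and the field, and we show how to correct an approximate solution by changing its asymptotic state. In Section 3 we study the pulses. In Section 4 we carry out the iteration and prove the theorem. In Section 5 we compare it with the analytic theory and say what remains open. Two lemmas are proved in the appendix.

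\section{The scattering problem}

We use the notation
\[
q_n=\int_\T e^{-inx}q(x)\,dx,\qquad \widehat u(t)=\int_\R e^{-iwt}u(w)\,dw,\qquad \langle t\rangle=(1+t^2)^{1/2},
\]
and $C_0$ is the space of continuous functions on $\T\times\R$ vanishing at infinity.

A solution of \eqref{HMF} is the transport of a real datum in $L^1$ along the characteristics $\ddot X=\kappa\im(\zeta e^{iX})$ of its own field. The force is bounded and Lipschitz, so the Cauchy problem is uniquely solvable in both time directions, as in \cite{D}. Let $d(f,f')$ be the supremum of $|\iint\varphi\,(f-f')|$ over the $1$-Lipschitz functions with $|\varphi|\le1$. Consider two solutions with $L^1$ norms at most $M$. Their flows from time $T$ to time $t\in[0,T]$ are Lipschitz and differ by at most $C\int_t^T|\zeta-\zeta'|$. Gronwall's lemma therefore gives
\begin{equation}\label{stab}
\sup_{[0,T]}|\zeta-\zeta'|+d(f(0),f'(0))\le C(T,M)\,d(f(T),f'(T)).
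\end{equation}

We fix a real $\omega\in C_0\cap L^1$ and set
\[
\eta(v)=\int_\T\omega(x,v)\,dx,\qquad O=\{v:\ \omega(\cdot,v)\text{ is not constant}\}.
\]
The set $O$ is open. If it is empty, $\omega$ is a stationary solution, so we suppose $O\ne\emptyset$. Put $\|\varphi\|_*=\|\varphi\|_{L^1}+\int t^2|\widehat\varphi(t)|\,dt$. Throughout we assume the following.

\medskip
\noindent\textbf{(H)} \emph{We have $\eta=\es+\er$, with real functions such that $\|\es\|_*<\infty$ and $\er\in C_c(O)$. The dispersion function}
\begin{equation}\label{disp}
D(w)=1+\frac\kappa2\int_0^\infty s\,\widehat{\es}(-s)e^{-iws}\,ds-\frac\kappa2\int\frac{\er(v)}{(v-w)^2}\,dv,\qquad w\in\R\setminus\supp\er,
\end{equation}
\emph{has no zeros in $\R\setminus O$.}
\medskip

Since $D\to1$ at infinity, $\supp\er\cup\{D=0\}$ is a compact subset of $O$. We fix a compact neighbourhood $K_0\subset O$ of it, with $K_0=\emptyset$ if it is empty. Constants may depend on $\kappa$, on $\omega$ and on these choices.

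We now define the space of the fields. Let $\|u\|_\sharp=\|u\|_{L^2}+\|u\|_{L^\infty}$. For $R\ge1$, an \emph{$R$-function} is a function $u\in L^2(\R)$ with $\supp\widehat u\subset[-R,R]$. We set
\[
\|u\|_B=\inf\Bigl\{\sum_jR_j\|u_j\|_\sharp:\ u=\sum_ju_j,\ u_j\text{ an $R_j$-function}\Bigr\},
\]
so that $B$ is the Besov space $B^1_{2,1}\cap B^1_{\infty,1}$. We denote by $B_T$ the space of the restrictions of $\widehat u$, $u\in B$, to $[T,+\infty)$, with the quotient norm. By Plancherel's theorem, $B_T$ embeds in $L^1$ and smooth compactly supported functions are dense in it. In particular $\|\zeta\|_{B_T}\to0$ as $T\to\infty$ for fixed $\zeta$. Dyadic decompositions give
\begin{align}
\|u\|_B&\le C\bigl(R\|u\|_\sharp+R^{-1}\|u''\|_\sharp\bigr)\qquad\text{for every }R\ge1,\label{B1}\\
\|\zeta\|_{B_T}&\le C\sum_{j\ge0}2^j\,\|\zeta\|_{(L^1\cap L^2)(\{t\ge T,\ 2^j\le1+t<2^{j+1}\})}.\label{B2}
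\end{align}
By \eqref{B1} and Bernstein's inequality, bounded functions with two bounded derivatives are pointwise multipliers of $B$. Since $e^{iws}$ has multiplier norm at most $1+|s|$, so are the elements of the algebra $\mathcal M=\{a+\widehat h:\ a\in\C,\ \langle s\rangle h\in L^1\}$.

\subsection{Estimates for the flow}

Let $\cI\varphi(t)=\int_t^\infty\varphi(s)\,ds$. The characteristic asymptotic to $x+vt$ is $X=x+vt+Y(t,x,v)$, where
\begin{equation}\label{eqY}
Y=\kappa\im\cI^2\bigl(\zeta e^{i(x+vt+Y)}\bigr).
\end{equation}
We estimate $Y$ in a norm which involves no regularity in $v$.

For $0\le a\le2$ and $R\ge1$ put $\pi_{a,R}(w)=R(1+R|w|)^{-a}$. An \emph{$(a,R)$-block} is a measurable function $m(t,v)$ such that, for every $v$, $m(\cdot,v)$ is the Fourier transform of an $R$-function bounded in modulus by $\pi_{a,R}$. The following rules hold on $t\ge0$, up to bounded constant factors. In each of them $R_0$ is the smallest of the scales involved.
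\begin{enumerate}
\item[(i)] If $m$ is an $(a,R)$-block and $a\le 1$, then $\cI m$ is $R$ times an $(a+1,3R)$-block.
\item[(ii)] The product of a $(2,R)$-block and a $(2,R')$-block is a $(2,R_0)$-block.
\item[(iii)] If $u$ is an $R$-function, and $m$ is $1$ or a $(2,R')$-block, then $\widehat u(t)e^{ivt}m$ is $\|u\|_\infty R_0^{-1}$ times a $(0,R_0)$-block.
\item[(iv)] If $m$ is a $(1,R)$-block, $m'$ is a $(1,R')$-block, and $m''$ is $1$ or a $(2,R'')$-block, then $mm'm''/(RR')$ is $R_0^{-2}$ times a $(\frac12,R_0)$-block.
\end{enumerate}
For (i), write $\cI m(t)=\int_0^\infty\psi(s/R)m(t+s)\,ds$, with $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[0,1]$. The symbol of this operator is $O(\pi_{1,R})$. Rules (ii) and (iii) follow from $\pi_{2,R}*\pi_{2,R'}\le C\pi_{2,R_0}$ and $\int\pi_{2,R}=2$. For (iv), bound both $\pi_{1,R}/R$ and $\pi_{1,R'}/R'$ by $(1+R_0|w|)^{-1}$. The convolution square of this function is at most $CR_0^{-1}(1+R_0|w|)^{-1/2}$, and convolution with $\pi_{2,R''}$ preserves this bound because $R''\ge R_0$.

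We also note that, for an $(a,R)$-block with $a>1$,
\begin{equation}\label{intv}
\int e^{-ivt}m(t,v)\varphi(v)\,dv=\widehat u(t),\quad\text{with $u$ an $R$-function and }|u|\le\pi_{a,R}*|\varphi| .
\end{equation}
In particular $\|u\|_B\le CR\|\varphi\|_\sharp$.

Let $\cA$ be the Banach space of the sums $\sum_j\lambda_je^{in_jx}m_j(t,v)$ on $t\ge0$, where $m_j$ is a $(2,R_j)$-block, with the norm $\inf\sum_j|\lambda_j|e^{|n_j|}$. By (ii) it is an algebra with a bounded product. It is closed under conjugation, and its elements are bounded and tend uniformly to zero as $t\to\infty$. We define $\cA'$ in the same way, with $m_j$ equal to $R_j^{-1}$ times a $(1,R_j)$-block.

\begin{lemma}\label{flow}
There is $\eps_0>0$ such that, for $\|\zeta\|_{B_0}<\eps_0$, equation \eqref{eqY} has a unique small real solution in $\cA$. The map $\zeta\mapsto(Y,\dot Y)\in\cA\times\cA'$ vanishes at $0$ and has bounded first and second derivatives. The map $Z_t^\zeta:(x,v)\mapsto(X,\dot X)$ is a measure preserving homeomorphism of $\T\times\R$. It depends only on $\zeta|_{[t,\infty)}$, and it is Lipschitz in $\zeta$ for the uniform norm.
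\end{lemma}

\begin{proof}
By (iii) and (i), the bilinear map $(\zeta,m)\mapsto\cI^l(\zeta e^{i(x+vt)}m)$ is bounded from $B_0\times(\C\oplus\cA)$ to $\cA'$ if $l=1$, and to $\cA$ if $l=2$. The contraction principle gives $Y$ and its smooth dependence on $\zeta$. The Picard iterates at time $t$ involve only later values of $\zeta$. The uniform estimate for the velocity follows from $\dot Y=-\kappa\im\cI(\zeta e^{iX})$ and $B_0\subset L^1$.

If $\zeta$ is smooth and compactly supported, $Z_t^\zeta$ is an area preserving diffeomorphism. In general it is a uniform limit of such maps, so it is continuous, proper and measure preserving. Its image is closed and of full measure, hence it is onto. It is injective because a characteristic determines $v=\lim\dot X$ and $x=\lim(X-vt)$.
\end{proof}

We call a field $\zeta\in L^1(0,\infty)$ \emph{admissible} if it belongs to $B_T$ for some $T$. The lemma defines $X$ and $Z^\zeta_t$ for large $t$, and the equation of the characteristics extends them to all $t\ge0$. For $g\in L^1$ set
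\[
\rho[\zeta,g](t)=\iint e^{-iX(t,x,v)}g(x,v)\,dx\,dv .
\]
We call the pair $(\zeta,g)$ \emph{exact} if $\zeta$ is admissible and $\zeta=\rho[\zeta,g]$. Then $f(t)=g\circ(Z_t^\zeta)^{-1}$ solves \eqref{HMF}, and we call it the solution of the pair. If $\zeta\in B_T$ and $\zeta=\rho[\zeta,g]$ on $[T,\infty)$ only, we obtain an exact pair by solving \eqref{HMF} backward from time $T$.

\subsection{Estimates for the field}

The part of $\rho[\zeta,g]$ of order zero in $\zeta$ is $\widehat{g_1}$. The part of order one is $L_{g_0}\zeta+L'_{g_2}\zeta$, where
\[
L_\varphi\zeta=-\frac\kappa2\int_t^\infty(s-t)\zeta(s)\widehat\varphi(t-s)\,ds,\qquad
L'_\varphi\zeta=\frac\kappa2\int_t^\infty(s-t)\overline{\zeta(s)}\,\widehat\varphi(t+s)\,ds .
\]
These formulas hold for compactly supported $\zeta$, and the operators are extended by continuity. If $\|\varphi\|_*<\infty$, then $L_\varphi$ acts on $\zeta=\widehat u$ by multiplying $u$ by an element of $\mathcal M$. Its norm on $B_T$ is at most $C\|\varphi\|_*$.

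For a smooth homogeneous state, conservation of area produces a cancellation in the nonlinear terms.

\begin{lemma}\label{smooth}
Let $\varphi=\varphi(v)$ with $\|\varphi\|_*<\infty$, and let $\|\zeta\|_{B_0}<\eps_0$. Then $\rho[\zeta,\varphi]-L_\varphi\zeta\in B_0$, and its derivative in $\zeta$ has norm at most $C\|\varphi\|_*\|\zeta\|_{B_0}$ on $B_0$.
\end{lemma}

\begin{proof}
By density we may take $\zeta\in C_c^\infty$ and $\varphi$ in the Schwartz class. The Poisson bracket $\{X,\dot X\}$ equals $1$, so $e^{-iX}=\{ie^{-iX},\dot X\}$. Integrating by parts,
\[
\rho[\zeta,\varphi]=i\int\varphi'(v)e^{-ivt}\Sigma(t,v)\,dv,\qquad \Sigma=\int e^{-ix-iY}\partial_x\dot Y\,dx .
\]
We have $\partial_x\ddot Y=\kappa\re(\zeta e^{iX})\partial_xX$, $\int\partial_xX\,dx=1$ and $\int e^{-2iX}\partial_xX\,dx=0$. Hence
\[
\dot\Sigma=\frac\kappa2\zeta e^{ivt}-i\int e^{-ix-iY}\dot Y\partial_x\dot Y\,dx .
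\]
Since $\Sigma=-\cI\dot\Sigma$, we obtain
\[
\rho[\zeta,\varphi]-L_\varphi\zeta=-\int\varphi'(v)e^{-ivt}\,\cI\Bigl(\int e^{-ix-iY}\dot Y\partial_x\dot Y\,dx\Bigr)dv .
\]
Regard the right side as a trilinear function of $(e^{-iY},\dot Y,\dot Y)\in(\C\oplus\cA)\times\cA'\times\cA'$. By (iv) and (i), each triple of blocks contributes to $\cI(\dots)$ a $(\frac32,3R_0)$-block times $R_0^{-1}$. The derivative $\partial_x$ is absorbed by the weights $e^{|n|}$. By \eqref{intv}, the trilinear map takes values in $B_0$ with norm at most $C\|\varphi'\|_\sharp\le C\|\varphi\|_*$. Lemma \ref{flow} concludes the proof.
\end{proof}

The field of a rough state does not lie in $B_T$, and we need a larger space. For $\Lambda\ge2$, a \emph{$\Lambda$-weight} is a smooth function $c:\R\to[0,1]$ with
\[
\supp c\subset[-\Lambda,\Lambda],\qquad\|c\|_{C^4}\le\Lambda,\qquad c\ge1/\Lambda\ \text{ on }K_0 .
\]
Let $W_{c,T}$ be the Banach space of the restrictions to $[T,\infty)$ of the functions $\widehat{c\varphi}+\widehat u$, with $\varphi\in C(\supp c)$ and $u\in B$, normed by $\inf(\|\varphi\|_\infty+\|u\|_B)$. For $\gamma\in L^1(\T\times\R)$, let $\|\gamma\|_c$ be the least constant such that $|\gamma_n(v)|\le\|\gamma\|_c\,e^{|n|}c(v)$ for all $n$ and $v$. We write
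\begin{equation}\label{split}
\rho[\zeta,\gamma]=\widehat{\gamma_1}+\Pi(e^{-iY}-1,\gamma),\qquad\Pi(m,\gamma)=\iint e^{-i(x+vt)}m\,\gamma\,dx\,dv .
\end{equation}

\begin{lemma}\label{rough}
Let $c$ and $c^\nu$ be $\Lambda$-weights, and let $m\in\cA$.
\begin{enumerate}
\item[(a)] $\|\Pi(m,\gamma)\|_{W_{c,0}}\le C(\Lambda)\|m\|_\cA\|\gamma\|_c$.
\item[(b)] If $\|\gamma^\nu\|_{c^\nu}$ is bounded and $\gamma_n^\nu\to0$ uniformly for each $n$, then $\|\Pi(m,\gamma^\nu)\|_{W_{c^\nu,0}}\to0$.
\item[(c)] As $T\to\infty$, $\|\widehat{c\varphi}\|_{W_{c,T}}\to0$ and $\|L'_{c\varphi}\|_{B_T\to W_{c,T}}\to0$. The convergence is uniform in $c$ and for $\varphi$ in a bounded equicontinuous set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{intv}, it suffices to bound $\|\widehat u\|_{W_{c,0}}$ when $u$ is an $R$-function with $|u|\le\pi_{2,R}*c$. Since $c\ge0$, we have $|c'|^2\le2\Lambda c$, and so $c(v)\le2c(w)+C|v-w|^2$. Using this for $|w|\le2\Lambda$, and the support of $c$ otherwise, we get
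\[
\pi_{2,R}*c\le C(c+b),\qquad b(w)=R^{-1}\langle w\rangle^{-2}.
\]
The function $u$ is its own convolution with a Schwartz kernel of width $1/R$. Therefore $|u^{(l)}|\le CR^l(c+b)$ for $l\le2$. We split
\[
u=c\,\frac u{c+b}+\theta u,\qquad\theta=\frac b{c+b}=\frac1{1+R\langle w\rangle^2c}.
\]
The quotient $u/(c+b)$ is continuous and bounded by $C$. From $|\theta^{(l)}|\le CR^l\theta$ we get $|(\theta u)^{(l)}|\le CR^lb$. Then $\|\theta u\|_B\le C$ by \eqref{B1}.

(b) For a single block the convergence holds in $B_0$, by \eqref{intv}. The general case follows from (a) and dominated convergence.

(c) By (a), both quantities are at most $C\|\varphi\|_\infty$. After extending and mollifying $\varphi$, we may therefore suppose that it is bounded in $C^4$. Then $|\widehat{c\varphi}(t)|\le C\langle t\rangle^{-4}$ and $|L'_{c\varphi}\zeta(t)|\le C\langle t\rangle^{-3}\|\zeta\|_{L^1(t,\infty)}$. We conclude by \eqref{B2}.
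\end{proof}

\subsection{Correction of approximate solutions}

An error $\widehat{c\varphi}+\widehat u$ will be removed in two ways: the first term by changing the asymptotic state, and the second by changing the field. For this the state must depend on a parameter $p\in\C\simeq\R^2$.

A \emph{family of type $\Lambda$} is a function $G(p,v)=\eta(v)+c(v)E(p,v)$, defined for $|p|\le r$, with the following properties. The function $c$ is a $\Lambda$-weight. The \emph{profile} $E$ is a continuous map from $\{|p|\le r\}\times\supp c$ to the real functions of mean zero in $L^2(\T)$. Its Fourier coefficients have two derivatives in $p$, continuous in $(p,v)$, and
\begin{equation}\label{family}
\|E\|_{L^2}\le\Lambda,\qquad|\partial_pE_n|\le\Lambda e^{|n|},\qquad|(\partial_pE_1)^{-1}|\le\Lambda,\qquad|\partial_p^2E_n|\le\Lambda'e^{|n|}
\end{equation}
for some $\Lambda'$. Here $\partial_pE_1$ is a real linear map of $\C$. It will be important that $r$ and $\Lambda'$ are not part of the type. A \emph{control} is a function $p\in C(\supp c;\C)$ with $\|p\|_\infty<r$. We write $G[p]$ for the state $G(p(v),v)$, which equals $\eta$ outside $\supp c$.

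\begin{Proposition}\label{correct}
For every $\Lambda$ there are $\eps(\Lambda)\in(0,\eps_0/4)$ and $C(\Lambda)$ with the following property. Let $G$ be a family of type $\Lambda$ and let $p$ be a control. Suppose that
\[
T\ge T_0,\qquad\|\zeta\|_{B_T}\le\eps(\Lambda),\qquad \delta:=\|\zeta-\rho[\zeta,G[p]]\|_{W_{c,T}}\le\delta_0 .
\]
Then there are $u\in B$, vanishing on $\{c\ge1/\Lambda\}$, and a control $p+q$, such that
\[
\zeta+\widehat u=\rho\bigl[\zeta+\widehat u,G[p+q]\bigr]\ \text{ on }[T,\infty),\qquad\|u\|_B+\|q\|_\infty\le C(\Lambda)\delta .
\]
Here $T_0$ depends only on $\Lambda$ and on the modulus of continuity of $v\mapsto E_2(p(v),v)$. The number $\delta_0>0$ depends only on $\Lambda$, $\Lambda'$ and $r-\|p\|_\infty$.
\end{Proposition}

\begin{proof}
Let $\mathcal X$ be the Banach space of the pairs $(u,q)\in B\times C(\supp c)$ with $u=0$ on $\{c\ge1/\Lambda\}$. Near $0\in\mathcal X$ we define, with values in $W_{c,T}$,
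\[
\mathcal F(u,q)=\zeta+\widehat u-\rho\bigl[\zeta+\widehat u,G[p+q]\bigr],\qquad
\mathcal L(u,q)=\widehat u-L_\eta\widehat u-\bigl(c\,\partial_pE_1(p)q\bigr)^\wedge .
\]

We first show that $\mathcal L$ is onto. If $u$ vanishes near $v$, then
\[
\cI^2(\widehat ue^{ivt})=-\int u(w)\,e^{i(v-w)t}(v-w)^{-2}\,dw,
\]
because both sides vanish at infinity and have the same second derivative. Hence $\widehat u-L_\eta\widehat u=\widehat{Du}$ on $\mathcal X$.

Let $\psi$ be a smooth function of $\Lambda c$, with values in $[0,1]$, equal to $1$ where $c\ge1/\Lambda$ and to $0$ where $c\le1/(2\Lambda)$. Fix a smooth $\psi_0\ge0$ supported in $K_0$ and equal to $1$ near $\supp\er\cup\{D=0\}$. Let $\widetilde D$ be obtained from \eqref{disp} by multiplying the last term by $1-\psi_0$. That term is then in $H^2$, so $\widetilde D\in\mathcal M$. We have
\[
\frac{1-\psi}D=(1-\psi)\frac{\overline{\widetilde D}}{|\widetilde D|^2+\psi_0}.
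\]
The denominator is bounded away from zero, so it is invertible in $\mathcal M$ by Wiener's lemma and the formula $(1/h)'=-h'/h^2$. Thus $(1-\psi)/D$ is a multiplier of $B$. The equation $\mathcal L(u,q)=\widehat{c\varphi}+\widehat{u_0}$ is solved by
\[
u=\frac{1-\psi}Du_0,\qquad q=-(\partial_pE_1(p))^{-1}\Bigl(\varphi+\frac\psi cu_0\Bigr).
\]
Hence every $e\in W_{c,T}$ has a preimage of norm at most $C_1(\Lambda)\|e\|$.

Next write $G[p+q]=\es+\gamma$, with $\gamma=\er+cE(p+q)$. Then $\|\gamma\|_c\le C(\Lambda)$. Lemmas \ref{flow}, \ref{smooth} and \ref{rough}(a), together with \eqref{split} and \eqref{family}, give
\[
\|d\mathcal F(u,q)-\mathcal L\|\le C(\Lambda)\bigl(\eps+\|u\|_B\bigr)+C(\Lambda,\Lambda')\|q\|_\infty+\|L'_{cE_2(p)}\|_{B_T\to W_{c,T}} .
\]
Choose $\eps$ small in terms of $\Lambda$, and choose $T_0$ by Lemma \ref{rough}(c). Then the right side is at most $1/(2C_1)$ on a ball whose radius depends only on $\Lambda$, $\Lambda'$ and $r-\|p\|_\infty$.

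We conclude with the iteration of Graves \cite{G}. Let $z_0=0$ and $z_{n+1}=z_n-h_n$, where $\mathcal Lh_n=\mathcal F(z_n)$ and $\|h_n\|\le C_1\|\mathcal F(z_n)\|$. If $\delta_0$ is small the iterates stay in the ball, and $\|\mathcal F(z_n)\|\le2^{-n}\delta$. They converge to a zero of $\mathcal F$ of norm at most $2C_1\delta$.
\end{proof}

\section{The echoes}

\subsection{The averaged effect of two pulses}

For an integer $k\ge3$, $\alpha\in\C$ and $\beta\in\R$, set
\[
\Delta=\im\bigl(\alpha e^{i(x+ky)}\bigr),\qquad\Psi(x,y)=x+k\Delta+\beta\sin\bigl(x+y+(k-1)\Delta\bigr).
\]
We define the operator $P=P_{k,\alpha,\beta}$ on functions on $\T$ by
\begin{equation}\label{defP}
\int\varphi\,Pq\,dx=\iint_{\T^2}\varphi(\Psi(x,y))\,q(x)\,dx\,dy .
\end{equation}
The function $\Psi$ is the first component of a composition of two area preserving shears of $\T^2$: first $(x+k\Delta,\,y-\Delta)$, and then $(x+\beta\sin(x+y),\,y-\beta\sin(x+y))$. Changing variables, we see that $Pq(x)$ is an average of values of $q$ at distance at most $k|\alpha|+|\beta|$ from $x$. The operator $P$ preserves constants and means. It is a contraction of $L^1$, $L^2$ and $C(\T)$, and it is strongly continuous in $(\alpha,\beta)$.

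Let $J_k$ denote the Bessel functions. For fixed $n$,
\begin{equation}\label{bessel}
\begin{split}
(Pq)_n={}&J_0(n\beta)q_n\\
&-\frac k2J_k(n\beta)\Bigl[\alpha(n+k-1)q_{n+k-1}-(-1)^k\bar\alpha(n-k+1)q_{n-k+1}\Bigr]+O(|\alpha|^2).
\end{split}
\end{equation}
Indeed, put $\theta=x+y$. The part of $e^{-in\Psi}$ of first order in $\alpha$ is
\[
-in\,e^{-in(x+\beta\sin\theta)}\bigl(k+(k-1)\beta\cos\theta\bigr)\im\bigl(\alpha e^{ik\theta-i(k-1)x}\bigr).
\]
The average in $\theta$ of $e^{\pm ik\theta-in\beta\sin\theta}$ is $J_{\pm k}(n\beta)$. With an extra factor $n\beta\cos\theta$ it is $\pm kJ_{\pm k}(n\beta)$. This gives \eqref{bessel}.

When $\alpha$ and $\beta$ are functions of $v$, we let $P$ act on states $g(x,v)$ for each $v$ separately.

\subsection{Estimates for the pulses}

Let $c$ be a $\Lambda$-weight, and let $\alpha,\beta\in C_c^\infty(\{c>0\})$, with $\beta$ real. Fix $\chi\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ on $[-\frac18,\frac18]$. For $\lambda,S\ge1$ and $\sigma=1/S$ put
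\[
\widetilde\alpha=\alpha e^{ik\lambda v^2},\qquad\widetilde\beta=\beta e^{i\lambda v^2},\qquad
A_k(\tau)=\frac{\chi(\sigma\tau)}{2\pi\kappa}\widehat{\widetilde\alpha}(\tau),\qquad A_1(\tau)=\frac{\chi(\sigma\tau)}{2\pi\kappa}\widehat{\widetilde\beta}(\tau),
\]
and define the pair of pulses
\[
\zeta_S(t)=\sigma A_k(t-kS)+\sigma A_1(t-S).
\]
The parameter $\lambda$ spreads each pulse in time, and it matters only in Lemma \ref{semi}(d). Since $\zeta_S$ is the transform of a $(k+1)S$-function,
\begin{equation}\label{size}
\|\zeta_S\|_{B_0}\le C(\Lambda)\,k\,(\|\alpha\|_\infty+\|\beta\|_\infty).
\end{equation}
On the other hand, for fixed $\lambda$, $\zeta_S\to0$ in $L^1$ and in $W_{c,0}$ as $S\to\infty$. For the second limit, note that up to $O(\sigma^\infty)$ in $B_0$ the field $\zeta_S$ is the transform of a function of size $O(\sigma)$ supported in a fixed compact subset of $\{c>0\}$. For the same reason $L_\varphi\zeta_S\to0$ in $W_{c,0}$ if $\|\varphi\|_*<\infty$.

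\begin{lemma}\label{average}
Let $g=\eta+cE$ with $E\in C(\supp c;L^2(\T))$. Fix $\lambda$, and suppose that $\|\zeta\|_{B_0}+\sup_S\|\zeta_S\|_{B_0}<\eps_0$. Then, as $S\to\infty$,
\[
\rho[\zeta+\zeta_S,g]\to\rho[\zeta,Pg]\ \text{ in }W_{c,0},\qquad
d\Bigl(g\circ(Z_T^{\zeta+\zeta_S})^{-1},(Pg)\circ(Z_T^\zeta)^{-1}\Bigr)\to0\ \text{ for each }T .
\]
\end{lemma}

\begin{proof}
Write $g=\es+\gamma$, so that $Pg=\es+P\gamma$. By Lemmas \ref{flow}--\ref{rough}, all the quantities in the statement are continuous, uniformly in $S$, with respect to $\zeta\in B_0$, to $\es$ in the norm $\|\cdot\|_*$, and to $\gamma/c\in C(\supp c;L^2)$. So we may assume that $\zeta\in C_c^\infty$ and that $g$, hence also $Pg$, is a Schwartz function.

\emph{One pulse.} Consider a pulse $\sigma A(\tau)$ centred at $\tau=0$, built from the amplitude $a=\widetilde\alpha$ or $a=\widetilde\beta$. The characteristic equal to $\xi+v\tau$ for $\tau\ge S/4$ is $\xi+v\tau+z$, where $z=\sigma\kappa\im\cI^2(Ae^{i(\xi+v\tau+z)})$. The function $A$ decays rapidly, uniformly in $S$. Gronwall's lemma, applied to this equation and to its derivatives, gives
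\begin{equation}\label{one}
z=z^1+O(\sigma^2\langle\tau\rangle),\qquad z^1=\sigma\kappa\im\cI^2\bigl(Ae^{i(\xi+v\tau)}\bigr)=O(\sigma\langle\tau\rangle).
\end{equation}
For $\tau\le-S/4$ the characteristic is the line
\begin{equation}\label{line}
\xi+O(\sigma)+\bigl(v-\sigma\im(a(v)e^{i\xi})+O(\sigma^2)\bigr)\tau .
\end{equation}
These bounds hold with all derivatives in $(\xi,v)$.

\emph{Two pulses.} Put $y=Sv$ and treat $y\in\T$ as an independent variable. From now on $O(\cdot)$ includes all derivatives in $(x,y,v)$. For $0\le m\le k$ we work in the window $t=mS+\tau\ge0$, $|\tau|\le S/2$. Let $\xi_m+v_m\tau$ be the line obtained by following $x+vt$ backward through the pulses centred after $mS$. With $\widetilde\Delta=\im(\widetilde\alpha e^{i(x+ky)})$, formula \eqref{line} gives
\[
\begin{array}{lll}
\xi_k=x+ky, & v_k=v,\\[2pt]
\xi_m=x+my+(k-m)\widetilde\Delta+O(\sigma),\quad & v_m=v-\sigma\widetilde\Delta+O(\sigma^2)\quad & (1\le m<k),\\[2pt]
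\xi_0=\Psi(x,y+\lambda v^2)+O(\sigma), & v_0=v+O(\sigma).
\end{array}
\]
In the second row the remainders depend on $(x,y)$ only through $x+ky$.

In each window $e^{-iX}=e^{-iv\tau}O(1)$. Expand the factor $O(1)$ in a Fourier series in $y$. At $y=Sv$, the mode $l\ne0$ oscillates in $v$ with frequency $|lS-\tau|\ge|l|S/2$. Integrating by parts in $v$, we obtain
\begin{equation}\label{twoscale}
\rho[\zeta+\zeta_S,g](t)=\iiint e^{-iX}g(x,v)\,dx\,dy\,dv+O(\sigma^\infty).
\end{equation}
In the same way, a term $e^{-iv\tau}O(\sigma^j\langle\tau\rangle^2)$ in $e^{-iX}$ contributes $O(\sigma^j\langle\tau\rangle^{-3})$ to this integral.

For $1\le m<k$, the shift $y\to y+2\pi/k$ fixes $v_m$ and adds $2\pi m/k$ to $\xi_m$. Hence $e^{-i\xi_m}$ times a function of $v_m$ has zero average in $y$. Since $k\ge3$, the same is true of $e^{-2i\xi_1}$ times a function of $v_1$. Both statements are obvious for $m=k$. There are now three cases.

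If $1<m<k$, then $X=\xi_m+v_m\tau$ and the integral in \eqref{twoscale} vanishes.

If $m=1$ or $m=k$, then by \eqref{one}
\[
e^{-iX}=e^{-i(\xi_m+v_m\tau)}(1-iz^1)+e^{-iv\tau}O(\sigma^2\langle\tau\rangle^2),
\]
with $z^1$ evaluated at $(\xi_m,v_m)$. The only part of the first term which survives the average in $y$ is
\[
-\frac{\sigma\kappa}2\int_\tau^\infty(s-\tau)A_m(s)e^{iv_m(s-\tau)}\,ds .
\]
Replacing $v_m$ by $v$ costs $e^{-iv\tau}O(\sigma^2\langle\tau\rangle^2)$. So the integral equals $L_{g_0}$ applied to the pulse at $mS$, plus $O(\sigma^2\langle\tau\rangle^{-3})$. Outside this window, $L_{g_0}$ applied to that pulse is $O(\sigma^\infty)$.

If $m=0$, then $X$ is the characteristic of $\zeta$ with asymptotic data $(\xi_0,v_0)$. Replacing these by $(\Psi(x,y+\lambda v^2),v)$ changes $e^{-iX}$ by $e^{-ivt}O(\sigma\langle t\rangle)$. By \eqref{defP}, the integral is $\rho[\zeta,Pg]+O(\sigma\langle t\rangle^{-3})$.

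Finally, $\rho[\zeta,Pg]=\widehat{(Pg)_1}$ for $t\ge S/2$, and $\rho[\zeta+\zeta_S,g]=\widehat{g_1}$ after the last window. Both functions decay rapidly. By \eqref{B2},
\[
\|\rho[\zeta+\zeta_S,g]-\rho[\zeta,Pg]-L_{g_0}\zeta_S\|_{B_0}=O(\sigma),
\]
which proves the first limit. For large $S$ we have $Z_T^{\zeta+\zeta_S}(x,v)=Z^\zeta_T(\xi_0,v_0)$, with $y=Sv$. The second limit follows by periodic averaging in $y$ and \eqref{defP}.
\end{proof}

To obtain \eqref{scat} we must also follow the coordinate $X-t\dot X=x+Y-t\dot Y$. For a compact set $K$ and $\zeta\in L^1(0,\infty)$, define
\[
I_K[\zeta](t)=\sup_{s\ge t,\ v\in K}\Bigl|\int_s^\infty\zeta(s')e^{ivs'}ds'\Bigr|,\qquad[\zeta]_K=\int_0^\infty I_K[\zeta]\,dt .
\]
This is a seminorm, possibly infinite. Clearly $[\mathbf 1_{t\ge T}\zeta]_K\le[\zeta]_K$ and $[\mathbf 1_{t\le T}\zeta]_K\le T\|\zeta\|_{L^1(0,T)}$. The next lemma is proved in the appendix.

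\begin{lemma}\label{semi}
\begin{enumerate}
\item[(a)] If $\zeta$ is admissible, $v\in K$ and $|\kappa|\int_t^\infty I_K[\zeta]\le\frac12$, then $|Y|+t|\dot Y|\le6|\kappa|\int_{t/2}^\infty I_K[\zeta]$.
\item[(b)] If $u\in B$ vanishes within distance $\ell>0$ of $K$, then $[\widehat u]_K\le C(\ell)\|u\|_B$.
\item[(c)] If $[\zeta]_K<\infty$, then $[\zeta-\chi(t/\nu)\zeta]_K\to0$ as $\nu\to\infty$.
\item[(d)] There is $C_0=C_0(\kappa)$ such that
\[
\limsup_{\lambda\to\infty}\limsup_{S\to\infty}\,[\zeta_S]_K\le C_0\,k\sup_K(|\alpha|+|\beta|).
\]
\end{enumerate}
\end{lemma}

\subsection{Insertion of the pulses}

We can now remove a factor $P$ from the asymptotic state, with an arbitrarily small change of the field in $L^1$.

\begin{Proposition}\label{insert}
For every $\Lambda$ there is $\eps_1(\Lambda)>0$ with the following property. Let $G$ be a family of type $\Lambda$ with weight $c$. Let $P=P_{k,\alpha,\beta}$, where $\alpha,\beta\in C_c^\infty(\{c>0\})$ and $k(\|\alpha\|_\infty+\|\beta\|_\infty)\le\eps_1(\Lambda)$. Suppose that $(\zeta,PG[p])$ is exact, with solution $f$. Then for every $\delta>0$ and every compact $K\subset\{c=1\}$ there is an exact pair $(\zeta',G[p'])$, with solution $f'$, such that
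\[
\|\zeta'-\zeta\|_{L^1}+d(f'(0),f(0))\le\delta,\qquad[\zeta'-\zeta]_K\le C_0\,k\sup_K(|\alpha|+|\beta|)+\delta .
\]
\end{Proposition}

\begin{proof}
Choose $\eps_1$ so that \eqref{size} gives $\|\zeta_S\|_{B_0}\le\eps(\Lambda)/2$. Fix $T\ge T_0$ with $\|\zeta\|_{B_T}<\eps(\Lambda)/2$, and fix $\lambda$ large according to Lemma \ref{semi}(d). Apply Lemma \ref{average} to an extension of $\zeta|_{[T,\infty)}$ of small norm. Since $\zeta=\rho[\zeta,PG[p]]$, we get
\[
\zeta+\zeta_S-\rho[\zeta+\zeta_S,G[p]]\to0\quad\text{in }W_{c,T}.
\]
For large $S$, Proposition \ref{correct} yields an exact pair with $p'=p+q$ and $\zeta'=\zeta+\zeta_S+\widehat u$ on $[T,\infty)$. Here $(u,q)\to0$ as $S\to\infty$, and $u=0$ on the neighbourhood $\{c\ge1/2\}$ of $K$.

By Lemmas \ref{flow} and \ref{average}, $d(f'(T),f(T))\to0$. By \eqref{stab}, $\zeta'\to\zeta$ uniformly on $[0,T]$ and $d(f'(0),f(0))\to0$. The bound on $[\zeta'-\zeta]_K$ follows from Lemma \ref{semi}(b) and (d).
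\end{proof}

\section{The iteration}

\subsection{Approximation of the asymptotic state}

The next lemma, proved in the appendix, shows that the terms of first order in \eqref{bessel} move the first Fourier mode in every direction.

\begin{lemma}\label{rank}
Let $q\in C(\T)$ be real and not constant. For $N$ large enough, the real linear map
\begin{equation}\label{lin}
(a_3,\dots,a_N)\mapsto\sum_{k=3}^N\Bigl(a_k\,k\,q_k+(-1)^k\,\bar a_k\,(k-2)\,\overline{q_{k-2}}\Bigr)
\end{equation}
from $\C^{N-2}$ to $\C$ is onto.
\end{lemma}

We choose smooth functions $c_j:\R\to[0,1]$, $j\ge1$, with nonempty compact supports $K_j\subset O$, such that
\[
c_1>0\ \text{ on }K_0,\qquad c_{j+1}=1\ \text{ near }K_j,\qquad\bigcup_jK_j=O .
\]
We also require that $\{c_j>0\}$ be a finite union of intervals with disjoint closures, and that $1-c_j$ be the square of a smooth function.

By compactness there is $N_j\ge3$ such that \eqref{lin}, with $q=\omega(\cdot,v)$ and $N=N_j$, is onto for all $v\in K_j$. Let $p\mapsto(a_{j,k}(p,v))_k$ be its right inverse of least norm, which is continuous in $v$. Given numbers $\beta_j>0$ with $N_j^2\beta_j\le2^{-j}$, set
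\[
\alpha_{j,k}=-\frac{2a_{j,k}(p,v)}{kJ_k(\beta_j)},\qquad Q_j(p,v)=P_{3,\alpha_{j,3},\beta_j}\cdots P_{N_j,\alpha_{j,N_j},\beta_j}.
\]
The operator $Q_j(0)$ is a convolution in $x$, independent of $v$. Let $\omega^j=\prod_{i\ge j}Q_i(0)\,\omega$. This is the convolution of $\omega$ with a probability measure supported in $|x|\le\sum_{i\ge j}N_i\beta_i$.

For $0\le c\le1$, let $H_c$ be the heat operator which multiplies the mode $n\ne0$ by $c^{n^2}$ and preserves the mean. It is also a convolution with a probability measure. We define
\begin{equation}\label{Gj}
G_j(p,v)=H_{c_j(v)}\,Q_j(p,v)\,\omega^{j+1}(\cdot,v)\ \text{ for }v\in K_j,\qquad G_j=\eta\ \text{ elsewhere},
\end{equation}
for $|p|\le r_j$. Note that $G_{j+1}[0]=\omega^{j+1}$ on $K_j$.

\begin{lemma}\label{choice}
We can choose $\Lambda_j$, arbitrarily small $\beta_j$, and $r_j$, so that the following holds for every $j$.
\begin{enumerate}
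\item[(a)] $G_j$ is a family of type $\Lambda_j$ with weight $c_j$, and $|\alpha_{j,k}|\le\beta_j$.
\item[(b)] Let $V$ be a product of at most $N_j$ operators $P_{k,\alpha(v),\beta(v)}$, with $k\le N_j$ and with continuous amplitudes bounded by $\beta_j$. Then $VG_{j+1}$ is a family of type $\Lambda_{j+1}$ with weight $c_{j+1}$, and its constant $\Lambda'$ is independent of $V$.
\item[(c)] $2N_j\beta_j\le\eps_1(\Lambda_{j+1})$.
\end{enumerate}
Moreover $G_j[p^j]\to\omega$ uniformly, for any sequence of controls $p^j$.
\end{lemma}

\begin{proof}
The point is that $\Lambda_j$ can be fixed before the $\beta_i$. Put $F=Q_j(p,v)\omega^{j+1}$. The profile of $G_j$ has coefficients $E_n=c_j^{n^2-1}F_n$ for $n\ne0$, with $E_{\pm1}=F_{\pm1}$. Hence it is continuous in $L^2$, and $\|E\|_{L^2}\le\|\omega\|_\infty$.

We compute $\partial_pF_n$ at $p=0$ from \eqref{bessel}. For $0<\beta\le1$ we have $|J_k(n\beta)/J_k(\beta)|\le C_k|n|^k$. For $n=1$ the derivative tends to the identity, uniformly on $K_j$, as $\sum_{i\ge j}N_i\beta_i\to0$; this follows from the definition of $a_{j,k}$. By \eqref{defP}, $|\partial_p^2F_n|\le C(j,\beta_j)n^2$. So there are $b_j>0$ and $C_j$, independent of the $\beta_i$, with the following property. If $\sum_{i\ge j}N_i\beta_i\le b_j$, and $r_j$ is small in terms of $\beta_j$, then for $|p|\le r_j$
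\begin{equation}\label{Ebound}
|\partial_pE_1-\mathrm{Id}|\le\tfrac14,\qquad|\partial_pE_n|\le C_j|n|^{N_j+1},\qquad|\partial^2_pE_n|\le C(j,\beta_j)n^2,\qquad|\alpha_{j,k}|\le\beta_j .
\end{equation}
This gives (a).

For (b), let $E$ be the profile of $G_{j+1}$ and let $m=N_{j+1}+3$. The profile of $VG_{j+1}$ is $VE$. By \eqref{defP}, the transpose of $V$ is an average of compositions with maps that are $O(\beta_j)$-close to the identity in $C^m$. Therefore $(VE)_n=\sum_lV_{nl}E_l$, with
\[
|V_{nl}|\le C\langle n\rangle^m\langle l\rangle^{-m},\qquad|V_{1l}-\delta_{1l}|\le C\beta_j\langle l\rangle^{-m},
\]
where $C$ depends only on $N_j$ and $m$. Together with \eqref{Ebound} for $j+1$, this gives \eqref{family} for small $\beta_j$, with $\Lambda_{j+1}$ independent of the $\beta_i$.

Now choose the $\beta_i$ so small that all these conditions and (c) hold. It is enough to impose finitely many upper bounds on each of them. Then choose the $r_j$.

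On $K_{j-1}$, for $j\ge2$, the function $G_j[p^j]$ is an average of values of $\omega$ at distance $O(2^{-j})$. Elsewhere it lies between $\min_x\omega$ and $\max_x\omega$. For every $\delta>0$, the set where $\max_x\omega-\min_x\omega\ge\delta$ is compact in $O$, so it is contained in some $K_j$. This proves the last statement.
\end{proof}

\subsection{The inductive step}

On $K_j$ we have $G_j[p]=H_{c_j}Q_j(p)\,G_{j+1}[0]$. We approximate $H_{c_j}Q_j(p)$ by a finite product of operators $P$ with small smooth amplitudes, and then we remove the factors one at a time.

\begin{Proposition}\label{step}
Let $(\zeta,G_j[p])$ be exact, with solution $f$, and let $\delta>0$. Then there is an exact pair $(\zeta',G_{j+1}[p'])$, with solution $f'$, such that
\[
\|\zeta'-\zeta\|_{L^1}+d(f'(0),f(0))\le\delta .
\]
If $j\ge2$, and $K\subset K_{j-1}$ is a given compact set, possibly empty, with $[\zeta]_K<\infty$, we can also arrange that
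\[
[\zeta']_{K_{j-1}}<\infty,\qquad[\zeta'-\zeta]_K\le2C_02^{-j}+\delta .
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: approximation of the operators.} Let $\Omega=\{c_{j+1}>0\}$. Extend the functions $\alpha_{j,k}(p(v),v)$ from $K_j$ to functions in $C_c(\Omega)$. Extend the constant $\beta_j$ to a real function in $C_c^\infty(\Omega)$. We keep all moduli at most $\beta_j$. Call $Q$ the corresponding extension of $Q_j(p)$. Mollifying the amplitudes $\alpha$, we obtain operators $Q^\nu$ whose amplitudes lie in $C_c^\infty(\Omega)$ and converge uniformly to those of $Q$.

Let $\psi_\nu\in C_c^\infty(\Omega)$ take values in $[0,1]$, be equal to $1$ on the points of $\Omega$ at distance at least $1/\nu$ from $\partial\Omega$, and satisfy $|\psi_\nu^{(l)}|\le C_l\nu^l$. For large $\nu$ set
\[
\mu_\nu=\Bigl(c_j+\frac{1-c_j}\nu\Bigr)^{\psi_\nu^2},\qquad c^\nu=\mu_\nu c_{j+1}\ge c_j .
\]
Then $c^\nu\to c_j$ in $C^4$. This is clear where $\psi_\nu=1$. Within distance $1/\nu$ of $\partial\Omega$, the derivatives of $\mu_\nu$ grow polynomially in $\nu$, while $c_{j+1}$ and its derivatives are $O(\nu^{-\infty})$.

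Since $1-c_j$ is a smooth square, $\mu_\nu=e^{-\vartheta^2}$ for some real $\vartheta\in C_c^\infty(\Omega)$ which vanishes where $c_j=1$. Near $0$ there is a smooth odd function $\phi$ with $J_0(\phi(s))=e^{-s^2}$. For a large integer $M$ put
\[
b=\phi\bigl(\vartheta/\sqrt M\bigr),\qquad U=P_{3,0,b}.
\]
The operator $U$ multiplies the mode $n$ by $J_0(nb)$. We have $J_0(b)^M=\mu_\nu$, and $J_0(nb)^M\to\mu_\nu^{n^2}$ uniformly in $v$ as $M\to\infty$. Also $|J_0(nb)|\le J_0(b)$ for all $n\ne0$ when $b$ is small.

Consequently, for $0\le l\le M$, $U^lQ^\nu G_{j+1}$ is a family with weight $\mu_\nu^{l/M}c_{j+1}\ge c_j$. Its profile is obtained from that of $Q^\nu G_{j+1}$ by keeping the modes $\pm1$ and multiplying the others by factors of modulus at most one. So its type $\Lambda^{(\nu)}$ can be taken independent of $l$ and $M$. We fix $M=M_\nu$ so large that
\begin{equation}\label{M}
3\|b\|_\infty\le\eps_1(\Lambda^{(\nu)}),\qquad\Bigl|\frac{J_0(nb)^M}{\mu_\nu}-\mu_\nu^{n^2-1}\Bigr|\le\frac1\nu\quad\text{for }1\le|n|\le\nu .
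\end{equation}
Let $G^\nu=U^MQ^\nu G_{j+1}$. Its weight is $c^\nu$, which converges in $C^4$. Hence the type of $G^\nu$ and its constants $r$ and $\Lambda'$ can be taken independent of $\nu$.

\emph{Step 2: an exact pair for $G^\nu$.} Let $E$ be the profile of $G_{j+1}$ and let $\Phi(v)=QE(0,v)$. Then $G_j[p]_n=c_j^{n^2}\Phi_n$ for $n\ne0$. For $|n|\ge2$, the continuous function $\Phi_n$ vanishes on $\partial\Omega$. By \eqref{M}, the profile $E^\nu$ of $G^\nu$ therefore satisfies
\begin{equation}\label{prof}
E^\nu_1(0,\cdot)\to\Phi_1,\qquad E_n^\nu(0,\cdot)\to c_j^{n^2-1}\Phi_n\quad(|n|\ge2),
\end{equation}
uniformly on $K_{j+1}$. In particular the time $T_0$ of Proposition \ref{correct}, for $G^\nu$ and the control $0$, can be taken independent of $\nu$. Fix $T\ge T_0$ so large that $\|\zeta\|_{B_T}$ is less than half of the corresponding $\eps$.

Let $\gamma^\nu=G^\nu[0]-G_j[p]$. The norms $\|\gamma^\nu\|_{c^\nu}$ are bounded, and each mode of $\gamma^\nu$ tends uniformly to zero. For any smooth $\varphi$,
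\[
\gamma_1^\nu=c^\nu\bigl(E_1^\nu(0,\cdot)-\Phi_1\bigr)+(c^\nu-c_j)(\Phi_1-\varphi)+(c^\nu-c_j)\varphi .
\]
The last term tends to zero in $B$, and $0\le c^\nu-c_j\le c^\nu$. The quotient $c_j/c^\nu$, extended by zero, is continuous on $K_{j+1}$. Taking $\varphi$ uniformly close to $\Phi_1$, we find $\|\widehat{\gamma_1^\nu}\|_{W_{c^\nu,T}}\to0$. By \eqref{split} and Lemma \ref{rough}(b),
\[
\|\zeta-\rho[\zeta,G^\nu[0]]\|_{W_{c^\nu,T}}=\|\rho[\zeta,\gamma^\nu]\|_{W_{c^\nu,T}}\to0 .
\]
The cutoffs $\chi(t/\nu)$ are uniformly bounded on $B_T$, so $\chi(t/\nu)\zeta\to\zeta$ in $B_T$. By Lemmas \ref{flow}--\ref{rough}, the error still tends to zero if $\zeta$ is replaced by $\chi(t/\nu)\zeta$.

Proposition \ref{correct} now gives exact pairs $(\zeta^\nu,G^\nu[q^\nu])$, with
\[
\zeta^\nu=\chi(t/\nu)\zeta+\widehat{u^\nu}\ \text{ on }[T,\infty),\qquad(u^\nu,q^\nu)\to0,\qquad u^\nu=0\ \text{ on }\{c_j\ge1/2\}.
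\]
The functions $\gamma^\nu$ tend weakly to zero in $L^2(\T\times K_{j+1})$. With Lemma \ref{flow}, this shows that the solutions $f^\nu$ of these pairs satisfy $d(f^\nu(T),f(T))\to0$. By \eqref{stab},
\[
\|\zeta^\nu-\zeta\|_{L^1}+d(f^\nu(0),f(0))\to0 .
\]
If $j\ge2$, Lemma \ref{semi}(b) and (c) also give $[\zeta^\nu]_{K_{j-1}}<\infty$ and $[\zeta^\nu-\zeta]_K\to0$. We fix a large $\nu$.

\emph{Step 3: removal of the factors.} The asymptotic state is now $U^MQ^\nu G_{j+1}[q^\nu]$. We apply Proposition \ref{insert} $M+N_j-2$ times, each time to the leftmost factor, with arbitrarily small errors. If $j\ge2$ we use the compact set $K_{j-1}$, on which all the weights equal $1$. The smallness condition holds by \eqref{M} for the factors $U$, and by Lemma \ref{choice} for the factors of $Q^\nu$.

Since $b=0$ on $K_{j-1}$, the factors $U$ change the field by an arbitrarily small amount in $[\cdot]_{K_{j-1}}$. The other factors change it by at most $2C_0N_j^2\beta_j\le2C_02^{-j}$ in total, up to an arbitrarily small error.
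\end{proof}

\subsection{The scattering result}

\begin{Theorem}\label{main}
Let $\kappa\ne0$, and let $\omega\in C_0\cap L^1(\T\times\R)$ be real and satisfy \textup{(H)}.
\begin{enumerate}
\item[(1)] There is a solution $f$ of \eqref{HMF} on $[0,+\infty)$, with $f(0)\in C_0\cap L^1$ and $\zeta\in L^1(0,\infty)$, such that
\[
\lim_{t\to+\infty}\|f(t,x+vt,v)-\omega(x,v)\|_{L^\infty\cap L^1}=0 .
\]
If $\omega\ge0$, then $f\ge0$.
\item[(2)] If $\omega$ depends on $x$, there are infinitely many such solutions.
\item[(3)] Suppose that $\er=0$ and that $D$ has no real zeros. Then for every $\delta>0$ the solution can be chosen so that $\int_0^\infty|\zeta|\,dt+d(f(0),\eta)<\delta$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may suppose $O\ne\emptyset$. For the field $0$ and the state $G_1[0]$, the error is $-\widehat{c_1E_1(0,\cdot)}$, where $E$ is the profile of $G_1$. By Lemma \ref{rough}(c) it tends to zero in $W_{c_1,T}$ as $T\to\infty$. So Proposition \ref{correct} gives an exact pair $(\zeta^1,G_1[p^1])$.

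Fix $\delta\in(0,1)$. We apply Proposition \ref{step} repeatedly, with errors $2^{-j}\delta$, and with $K=K_{j-2}$ for $j\ge3$. We obtain exact pairs $(\zeta^j,g^j)$, where $g^j=G_j[p^j]$, with solutions $f^j$, such that
\begin{gather}
\|\zeta^{j+1}-\zeta^j\|_{L^1}+d(f^{j+1}(0),f^j(0))\le2^{-j}\delta,\label{sum1}\\
[\zeta^j]_{K_{j-2}}<\infty,\qquad[\zeta^{j+1}-\zeta^j]_{K_{j-2}}\le C2^{-j}\qquad(j\ge3).\label{sum2}
\end{gather}
Let $\zeta$ be the limit of $\zeta^j$ in $L^1$.

Let $Y^j$ be the displacement for $\zeta^j$, and put $\Gamma^j_t(x,v)=(x+Y^j-t\dot Y^j,\,v+\dot Y^j)$. The function $h^j(t,x,v)=f^j(t,x+vt,v)$ satisfies $h^j(t)\circ\Gamma_t^j=g^j$. Since $\Gamma^j_t$ is a bijection,
\begin{equation}\label{hj}
\|h^j(t)-\omega\|_\infty\le\|g^j-\omega\|_\infty+\|\omega\circ\Gamma_t^j-\omega\|_\infty .
\end{equation}
By \eqref{sum1}, the functions $|\zeta^j|$ have a common integrable majorant. Hence $\dot Y^j$ is bounded and tends to zero as $t\to\infty$, uniformly in $j,x,v$.

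Fix $l$. By \eqref{sum2}, the functions $I_{K_l}[\zeta^j]$, $j\ge l+2$, also have a common integrable majorant. By Lemma \ref{semi}(a), $\Gamma_t^j$ tends to the identity on $\T\times K_l$ as $t\to\infty$, uniformly in $j\ge l+2$. For $v\notin K_l$, a displacement in $x$ changes $\omega(x,v)$ by at most $\sup_{v\notin K_l}(\max_x\omega-\min_x\omega)$, which tends to zero as $l\to\infty$. Since $\omega$ is uniformly continuous and $g^j\to\omega$ uniformly, \eqref{hj} gives
\begin{equation}\label{double}
\lim_{t\to\infty}\limsup_{j\to\infty}\|h^j(t)-\omega\|_\infty=0 .
\end{equation}

Let $\Theta_t^j$ be the flow of $\zeta^j$ from time $0$ to time $t$, followed by the map $(x,v)\mapsto(x-vt,v)$. Define $\Theta_t$ from $\zeta$ in the same way. For fixed $t$, $\Theta_t^j\to\Theta_t$ uniformly, and
\[
\|f^j(0)-\omega\circ\Theta_t^j\|_\infty=\|h^j(t)-\omega\|_\infty .
\]
By \eqref{double}, $f^j(0)$ is a Cauchy sequence in the uniform norm. Its limit $f^{\rm in}$ satisfies
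\begin{equation}\label{final}
\lim_{t\to\infty}\|f^{\rm in}-\omega\circ\Theta_t\|_\infty=0 .
\end{equation}
In particular $f^{\rm in}\in C_0$, and $f^{\rm in}\ge0$ if $\omega\ge0$.

Let $f$ be the transport of $f^{\rm in}$ by the flow of $\zeta$. The operators in \eqref{Gj} are contractions of $L^1(\T)$, and $\dot Y^j$ is bounded. Hence
\[
\iint_{|v|>R}|f^j(t)|\le\iint_{|v|>R-C}|\omega|
\]
for all $j$ and $t$, and the same holds for $f$. So $f^j(t)\to f(t)$ in $L^1$. It follows that $\zeta$ is the field of $f$, and $f$ solves \eqref{HMF}. Now \eqref{final} is \eqref{scat}, and the last bound gives the convergence in $L^1$. This proves (1).

For (2), replace $c_1$ by $\theta c_1$, with $0<\theta<1$. This does not affect the choice of $\beta_j$ and $r_j$. The resulting states $g^{1,\theta}$ tend to $\eta$ in $L^1$ as $\theta\to0$. They are all different from $\eta$ if the $\beta_j$ are small enough. Indeed, $Q_1(p,v)\omega^2$ is then uniformly close to $\omega$ on $K_1$, so it is not constant in $x$, and $H_c$ is injective for $c>0$. Thus infinitely many of the $g^{1,\theta}$ are distinct.

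The initial datum of an exact pair determines its field, and hence its asymptotic state. So infinitely many of the data $f^{1,\theta}(0)$ are distinct. By \eqref{sum1}, with $\delta$ arbitrary, each of them is in the $d$-closure of the set of initial data of solutions as in (1). This set is therefore infinite.

In case (3) we have $K_0=\emptyset$. The families with weights $\theta c_1$ then have a common type and a common $T_0$. Fix $T\ge T_0$. The function $E_1(0,\cdot)$ does not depend on $\theta$. Approximating it uniformly by smooth functions, we see that $\|\widehat{\theta c_1E_1(0,\cdot)}\|_{W_{\theta c_1,T}}\to0$ as $\theta\to0$. Proposition \ref{correct} and \eqref{stab}, used with the stationary solution $\eta$, give $\|\zeta^{1,\theta}\|_{L^1}+d(f^{1,\theta}(0),\eta)\to0$. We conclude by \eqref{sum1}.
\end{proof}

\begin{Remark}
If $f(0)\in C_0\cap L^1$ and \eqref{scat} holds, then $\omega\in C_0$, and $\omega\in L^1$ by Fatou's lemma. So for a given average $\eta$ as in (3), the theorem identifies all the asymptotic states of such solutions: they are exactly the functions of $C_0\cap L^1$ with average $\eta$.
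\end{Remark}

\begin{Remark}
Hypothesis (H) says nothing about complex zeros of the dispersion function. For example, let $\eta$ be a Maxwellian of mass one and variance $\vartheta$. Then $\im D(w)=0$ only at $w=0$, and $D(0)=1+\kappa/(2\vartheta)$. So (H) holds for every $\kappa\ne-2\vartheta$, including the unstable range $\kappa<-2\vartheta$. It also holds at $\kappa=-2\vartheta$ if $\omega(\cdot,0)$ is not constant.
\end{Remark}

\section{Continuous vs analytic}

On the imaginary axis of the Laplace variable, the stability condition of \cite{BCR} says that $D$ has no real zeros. The states of Theorems 2.1 and 3.1 of that paper therefore fall under part (3) of Theorem \ref{main}. For existence, analyticity is replaced by continuity, stability is replaced by (H), and no smallness is required.

The two theories differ on uniqueness. An analytic state determines one solution in the analytic class of \cite{BCR}. For the Vlasov-Poisson equation, the map from the initial datum to the asymptotic state is injective on small Gevrey perturbations \cite{IPWW}. Theorem \ref{main} shows that for \eqref{HMF} this map is not injective on continuous data, and that its fibre is infinite over every inhomogeneous state considered in \cite{BCR}. We claim no rate in \eqref{scat} for our solutions, and no regularity beyond continuity.

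We do not know whether (H) can be removed, that is, whether every function in $C_0\cap L^1$ is an asymptotic state. The operators $P$ only rearrange a state in $x$, so they give no control at velocities outside $O$. The errors produced at those velocities have to be absorbed by the linear theory, and this is why (H) is assumed.

\section*{Appendix: proofs of Lemmas \ref{semi} and \ref{rank}}

\begin{proof}[Proof of Lemma \ref{semi}]
Write $I=I_K[\zeta]$.

(a) Integrate by parts in $\dot Y=-\kappa\im\int_t^\infty\zeta e^{ivs}e^{i(x+Y)}ds$. This gives
\[
|\dot Y(t)|\le|\kappa|I(t)+|\kappa|\int_t^\infty I\,|\dot Y|\,ds .
\]
Since $\dot Y$ is bounded and $I$ is nonincreasing, $|\dot Y(s)|\le2|\kappa|I(s)$ for $s\ge t$. We conclude using $Y=-\cI\dot Y$ and $tI(t)\le2\int_{t/2}^tI$.

(b) Let $\psi$ be smooth and equal to $1/(iw)$ for $|w|\ge\ell$. For $v\in K$,
\[
\int_t^\infty\widehat u(s)e^{ivs}ds=e^{ivt}\int u(w)\psi(w-v)e^{-iwt}dw ,
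\]
because both sides vanish at infinity and have the same derivative. On the right, decompose $u$ into $R_j$-functions $u_j$. Since $\psi\in H^2$, Plancherel's theorem and the Cauchy-Schwarz inequality bound the $j$-th term by $C\|u_j\|_{L^2}\langle(t-R_j)_+\rangle^{-2}$. This bound is nonincreasing in $t$, and its integral is at most $CR_j\|u_j\|_{L^2}$.

(c) An integration by parts gives $I_K[\zeta-\chi(t/\nu)\zeta](t)\le CI(\max(t,\nu/8))$. We conclude by dominated convergence.

(d) Let $a=\alpha e^{i\lambda w^2}$, with $\alpha\in C_c^\infty$. Completing the square,
\[
\widehat a(s)=(i\pi/\lambda)^{1/2}e^{-is^2/(4\lambda)}\alpha_\lambda\bigl(s/(2\lambda)\bigr),\qquad \widehat{\alpha_\lambda}(\xi)=e^{-i\xi^2/(4\lambda)}\widehat\alpha(\xi),
\]
and $\alpha_\lambda\to\alpha$ in the Schwartz class. Hence
\[
\Bigl|\int_\tau^\infty\widehat a(s)e^{ivs}ds\Bigr|=2\sqrt{\pi\lambda}\,\Bigl|\int_{\tau/(2\lambda)}^\infty\alpha_\lambda(w)e^{-i\lambda(w-v)^2}dw\Bigr| .
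\]
Partial Fresnel integrals are bounded. So, after an integration by parts, the region $|w-v|\le\lambda^{-1/4}$ contributes at most $C|\alpha(v)|+o(1)$, with $C$ absolute. On the remaining region the derivative of the phase is at least $2\lambda^{3/4}$ in modulus, and the contribution is $O(\lambda^{-1/4})$. Both bounds are uniform in $\tau$ and $v$.

We apply this to $\widetilde\alpha$ and $\widetilde\beta$. The cutoff $\chi(\sigma\tau)$ costs $O(\sigma^\infty)$. Thus
\[
I_K[\zeta_S]\le\sigma\Bigl(C\sup_K(|\alpha|+|\beta|)+o(1)\Bigr)
\]
as $S\to\infty$ and then $\lambda\to\infty$. Since $I_K[\zeta_S]$ vanishes for $t\ge(k+1)S$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rank}]
The images of \eqref{lin} increase with $N$. If none of them is $\C$, there is $z$ with $|z|=1$ such that $\re(z\,\cdot)$ vanishes on all of them. This means that
\[
z\,k\,q_k+(-1)^k\,\bar z\,(k-2)\,q_{k-2}=0\qquad\text{for all }k\ge3 .
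\]
Hence, for $l=1,2$, there is $x_l$ such that $nq_ne^{inx_l}=lq_le^{ilx_l}$ for all $n\ge1$ with $n\equiv l\pmod2$. Take $\varphi\in C_c^\infty(0,\infty)$ with $\int\varphi=2$. Then
\[
\sum_{n\equiv l}\frac nN\,\varphi\Bigl(\frac nN\Bigr)q_ne^{inx_l}\longrightarrow lq_le^{ilx_l}\qquad\text{as }N\to\infty .
\]
The left side is the value at $x_l$ of the convolution of $\frac12(q+(-1)^lq(\cdot+\pi))$ with a kernel which, by Poisson's formula, is bounded in $L^1(\T)$ uniformly in $N$. This convolution vanishes for large $N$ if $q$ is a trigonometric polynomial. So it tends to zero for every continuous $q$. Therefore $q_1=q_2=0$, and then $q_n=0$ for all $n\ge1$. Since $q$ is real, it is constant, a contradiction.
\end{proof}

\end{document}
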